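\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\Sph}{\mathbb S^{N-1}}
\newcommand{\En}{\mathcal E}
\DeclareMathOperator{\capa}{Cap}

\title[Continuous symmetry breaking on general graphs]{Continuous symmetry breaking on graphs\\ of dimension greater than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spin $O(N)$ model, for every $N\ge2$, on graphs that need not have any symmetry.
\begin{itemize}[leftmargin=*, topsep=0.5em, itemsep=0.5em]
\item On every finite rooted network, each spin has correlation at least $1-C_qN/\lambda_q$ with the root. Here $q>2$ is arbitrary and $\lambda_q$ is the smallest $q$-capacity between a vertex and the root. The bound survives random dilution of the couplings, and is false for $q<2$.
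\item Consequently, the model is ordered at low temperature on every graph of spectral or isoperimetric dimension greater than two, even after percolation with $p$ close to $1$. On a transitive graph, an ordered phase exists exactly when the graph is transient.
\end{itemize}
The proof is short and uses neither reflection positivity nor a multiscale expansion.
\end{abstract}

\maketitle

\section{Main results}\label{sec:main}

Let $G=(V,E)$ be a finite graph with at least two vertices and a root $o\in V$. Parallel edges are allowed. Let $N\ge2$, and let $J=(J_e)_{e\in E}$ be non-negative couplings. The \emph{spin $O(N)$ model} $\langle\cdot\rangle_J$ is the probability measure on $(\Sph)^V$ whose density with respect to the uniform measure is proportional to
\[
\exp\Big(\sum_{e=xy\in E}J_e\,\sigma_x\cdot\sigma_y\Big).
\]
For $f:V\to\mathbb R$ and $e=xy$, write $|\nabla_ef|:=|f(x)-f(y)|$. Given $q>1$, define the \emph{$q$-energy} of $f$ and the \emph{$q$-capacity} of a vertex $x\neq o$ by
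\[
\En_q(f):=\sum_{e\in E}J_e|\nabla_ef|^q,\qquad
\capa_q(x):=\min\{\En_q(f):f(o)=0,\ f(x)=1\}.
\]
Thus $\capa_2(x)$ is the effective conductance between $x$ and $o$. Our first theorem shows that the single number
\[
\lambda_q(J):=\min_{x\ne o}\capa_q(x)
\]
is enough to guarantee long-range order.

\begin{theorem}\label{thm:finite}
For every $q>2$ there is a constant $C_q<\infty$ such that, for every $N\ge2$, every finite rooted graph with couplings $J$, and every vertex $x$,
\[
\langle\sigma_o\cdot\sigma_x\rangle_J\ \ge\ 1-\frac{C_q\,N}{\lambda_q(J)}.
\]
More generally, the same lower bound holds for $\mathbb E\langle\sigma_o\cdot\sigma_x\rangle_K$ whenever $K=(K_e)_{e\in E}$ are independent random couplings in $[0,\infty)$ with
\begin{equation}\label{eq:random}
\mathbb P(K_e<J_e)\le\tfrac12e^{-J_e}\qquad\text{for every }e\in E.
\end{equation}
\end{theorem}

Now let $G$ be infinite, connected and locally finite. For a finite set of vertices $\Lambda$, let $G_\Lambda$ be the graph obtained by merging all other vertices into a root $o$ and deleting loops. Let $\omega\in\{0,1\}^E$ be Bernoulli bond percolation of parameter $p$, with expectation $\mathrm E_p$. The \emph{uniform magnetization} at inverse temperature $\beta$ is
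\[
m_N(\beta,p):=\inf_{\Lambda}\ \min_{x\in\Lambda}\ \mathrm E_p\langle\sigma_o\cdot\sigma_x\rangle_{G_\Lambda,\,\beta\omega}.
\]
The usual, undiluted model corresponds to $p=1$. We say that $G$ has \emph{spectral dimension greater than two} if there are $d>2$ and $C<\infty$ such that simple random walk satisfies
\begin{equation}\label{eq:heat}
\mathbb P_x(X_t=y)\le C\deg(y)\,t^{-d/2}\qquad\text{for all }x,y\in V\text{ and }t\ge1.
\end{equation}

\begin{theorem}\label{thm:infinite}
If $G$ has spectral dimension greater than two, then there is $C=C(G)<\infty$ such that, for all $N\ge2$, $\beta>0$ and $p\in(\frac12,1]$,
\[
m_N(\beta,p)\ \ge\ 1-\frac{C\,N}{\min\big\{\beta,\ \log\frac1{2(1-p)}\big\}}.
\]
For a quasi-transitive graph and any $N\geq2$, we have $m_N(\beta,1)>0$ for some $\beta$ if and only if the graph is transient.
\end{theorem}

\section{Consequences and comments}\label{sec:comments}

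\begin{enumerate}[leftmargin=*, topsep=1em, itemsep=1em, label=\arabic*.]

\item Which graphs have a phase transition? For percolation and the Ising model, Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY} showed that isoperimetric dimension greater than four suffices when degrees are bounded. Easo, Severo and Tassion \cite{EST} replaced this by uniform transience, which covers all dimensions greater than two. The sharp threshold, dimension greater than one, was reached in 2026; see \cite{HST} and the references there. These last results rest on the Peierls argument, which is not available for continuous spins. Theorem~\ref{thm:infinite} gives the sharp dimension threshold for all the $O(N)$ models with $N\geq2$.

\item A $d$-dimensional isoperimetric inequality, $|\partial S|\ge c\,(\sum_{x\in S}\deg(x))^{(d-1)/d}$ for all finite $S$, implies \eqref{eq:heat}; see \cite[Section 14]{Woe}. Theorem~\ref{thm:infinite} therefore applies whenever $\operatorname{Dim}(G)>2$ in the notation of \cite{EST}. Spins in different clusters are uncorrelated, so $m_N(\beta,p)\le\inf_x\mathrm P_p(x\leftrightarrow\infty)$. The theorem thus strengthens the result of \cite{EST} that these graphs percolate uniformly for some $p<1$.

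\item On $\mathbb Z^d$ with $d\ge3$, long-range order is due to Fr\"ohlich, Simon and Spencer \cite{FSS}. Their proof uses reflection positivity and so needs exact symmetries; see \cite{Han} for the difficulties on general graphs. Balaban developed a renormalization group approach on $\mathbb Z^d$ in a series of papers beginning with \cite{Bal}, and Pemantle and Steif \cite{PS} studied trees. For $N=2$, correlation inequalities make other routes possible \cite{KK,GS}. In particular, the method of Garban and Spencer \cite{GS}, which builds on \cite{AMMSS}, works from the unpredictable paths of \cite{BPP}. In the physics literature, Burioni, Cassi and Vezzani \cite{BCV} argued that order follows from a related condition, transience on average. To our knowledge that argument has not been turned into a mathematical proof.

\item The dimension two and the order of magnitude $N/\beta$ are both optimal. Indeed, the Mermin--Wagner argument, extended to graphs in \cite{Cas,MW} and recalled in Section~\ref{sec:infinite}, gives
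\begin{equation}\label{eq:MW}
\langle\sigma_o\cdot\sigma_x\rangle_J^2\ \le\ 1-\frac{N-1}{N-1+\capa_2(x)}.
\end{equation}
Taking large boxes in $\mathbb Z^2$ shows that Theorem~\ref{thm:finite} fails for every $q<2$.

\item By \eqref{eq:MW}, a graph with $m_N(\beta,1)>0$ must be uniformly transient in the sense of \cite{EST}. We do not prove the converse, because our constant $C_q$ diverges as $q\downarrow2$. The converse would follow from the endpoint case.
\begin{conjecture}
Theorem~\ref{thm:finite} also holds for $q=2$.
\end{conjecture}

\item Graphical Sierpi\'nski carpets satisfy two-sided polynomial heat kernel bounds \cite{BB}, so the transient ones satisfy \eqref{eq:heat}. The $O(N)$ model on such a graph therefore has an ordered phase if and only if the graph is transient. The case $N=2$ was asked in \cite[Problem 8.2]{Chen}.

\item Theorem~\ref{thm:finite} assumes no upper bound on degrees or couplings, and $\lambda_q(J)$ increases with $J$. The lower bound therefore persists when arbitrary ferromagnetic pair interactions are added, although we use no monotonicity of correlations in $J$. Condition \eqref{eq:random} also covers couplings $\beta c_e$ with $(c_e)$ i.i.d.\ of any law on $(0,\infty)$. On the graphs of Theorem~\ref{thm:infinite}, the averaged magnetization of this model tends to $1$ as $\beta\to\infty$.

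\item One constant $C$ works in Theorem~\ref{thm:infinite} for all transient Cayley graphs, whatever their degree. We check this at the end of Section~\ref{sec:infinite}.

\item Here is the idea of the proof. We attach pins that pull the spins in prescribed directions, and claim that the free energy cost of doing so is at least a small multiple of the $q$-energy of the prescribed twist. Consider pins that violate this claim almost as badly as possible. No further pin can make matters much worse, and this forces every spin to stay near a deterministic direction. Now make the twist oscillate $k$ times faster. Its cost is multiplied by at most a constant times $k^2$. Its $q$-energy is multiplied by about $k^q$, unless much of that energy sits on edges across which the direction jumps. Such edges are costly for an elementary reason, so we reach a contradiction when $q>2$.

Choosing a worst case and transforming it into a worse one is familiar from proofs of Gaussian domination. Our use of maximality is also reminiscent of the maximal chained sequences in \cite{EST}. An estimate proved simultaneously for all pin sets is central to the recent proof of order for the quantum Heisenberg ferromagnet on $\mathbb Z^d$ \cite{OAI}, where the mechanism is different.
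\end{enumerate}

\section{Background and notation}\label{sec:notation}

In Sections~\ref{sec:notation}--\ref{sec:finite} we fix $q>2$, $N\ge2$, a finite rooted graph $G=(V,E)$, couplings $J$ with
\[
\lambda:=\lambda_q(J)>0,
\]
and independent random couplings $K$ satisfying \eqref{eq:random}. The deterministic case is $K=J$. Spins always interact through $K$, while $q$-energies are always computed with $J$.

\subsection*{Spins} We write $dw$ for the uniform probability measure on $\Sph$, and $w^1,\dots,w^N$ for the coordinates of $w$. For $s\in[0,\pi/2]$, set
\[
v(s):=(\cos s,\sin s,0,\dots,0).
\]
We will use the bound $1-\cos t\ge t^2/3$, valid for $|t|\le\pi/2$.

\subsection*{Pinnings} A \emph{pin} is a new vertex joined to one vertex of $V\setminus\{o\}$ by a new edge $e$, on which $J_e=K_e=\lambda$. Several pins may be attached to the same vertex. A \emph{pinning} consists of finitely many pins together with a function
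\[
\xi:T\to[0,\pi/2],\qquad T:=\{o\}\cup\{\text{the pins}\}.
\]
We denote the pinning by $\xi$ and the enlarged graph by $G_\xi$. The pinning $g\circ\xi$ has the same pins as $\xi$. The pinning $\xi\oplus(x,s)$ has one more pin, attached to $x$ and carrying the value $s$.

\subsection*{The cost of a pinning} Fix $\sigma_a=v(\xi(a))$ for $a\in T$, and define
\[
Z_K(\xi):=\int\prod_{e=xy\in E(G_\xi)}e^{K_e(\sigma_x\cdot\sigma_y-1)}\prod_{x\in V\setminus\{o\}}d\sigma_x .
\]
Let $\langle\cdot\rangle_{K,\xi}$ be the associated probability measure. When there are no pins, rotation invariance shows that this integral does not depend on $\xi(o)$, and we call it $Z_K$. Each pin contributes a factor at most $1$, so
\[
F_K(\xi):=\log\frac{Z_K}{Z_K(\xi)}\ge0,\qquad F(\xi):=-\log\mathbb E\big[e^{-F_K(\xi)}\big]\ge0 .
\]
We call $F(\xi)$ the \emph{cost} of $\xi$.

Let $\mathbf P_\xi$, with expectation $\mathbf E_\xi$, be the following law of $(K,\sigma)$. First sample $K$ with density $e^{F(\xi)-F_K(\xi)}$ relative to $\mathbb P$. Then sample $\sigma$ from $\langle\cdot\rangle_{K,\xi}$. For $x\in V\setminus\{o\}$ and $w\in\Sph$, put
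\[
\rho_x(w):=\mathbf E_\xi\big[e^{\lambda(w\cdot\sigma_x-1)}\big].
\]
This function records the cost of one more pin: directly from the definitions,
\begin{equation}\label{eq:onepin}
\rho_x(v(s))=\exp\big(F(\xi)-F(\xi\oplus(x,s))\big).
\end{equation}

\subsection*{Noisy spins} Let $z:=\int e^{\lambda(w^1-1)}dw$. Given $(K,\sigma)$, let $\tau_x\in\Sph$ have density $z^{-1}e^{\lambda(w\cdot\sigma_x-1)}$. Under $\mathbf P_\xi$, the vector $\tau_x$ then has density $\rho_x/z$.

\begin{lemma}\label{lem:noise}
For every $\eps\in(0,1)$ there is $A<\infty$, depending only on $\eps$, such that $\lambda\ge AN$ implies
\[
z\ge e^{-\eps\lambda}\qquad\text{and}\qquad\mathbf E_\xi|\tau_x-\sigma_x|\le\eps .
\]
\end{lemma}

\begin{proof}
Let $r\le1$. The sphere can be covered by at most $(3/r)^N$ caps of Euclidean radius $r$, so each such cap has measure at least $(r/3)^N$. Hence $z\ge(r/3)^Ne^{-\lambda r^2/2}$. Taking $r=\sqrt\eps$ gives the first bound when $\lambda/N$ is large.

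Next, $\mathbf P_\xi(|\tau_x-\sigma_x|\ge\eps/2)\le z^{-1}e^{-\lambda\eps^2/8}$. By the first bound with $\eps^2/16$ in place of $\eps$, this is at most $\eps/4$ when $\lambda/N$ is large. The second bound follows because $|\tau_x-\sigma_x|\le2$.
\end{proof}

\section{Three inequalities for pinned spins}\label{sec:spins}

This section contains everything that we use about the $O(N)$ model. Each of the three inequalities comes from a classical positivity property.

\subsection*{Amplifying a twist}
We start from the positivity behind the random walk representation of \cite{BFS}.

\begin{lemma}\label{lem:expansion}
Fix $K$ and the set $T$. If the spins on $T$ are set to arbitrary unit vectors $(w_a)_{a\in T}$, then the integral defining $Z_K(\xi)$ equals
\[
\sum_{n}c_n\prod_{\{a,b\}\subset T}(w_a\cdot w_b)^{n_{ab}} .
\]
The sum runs over families $n$ of non-negative integers indexed by pairs of distinct elements of $T$. The coefficients $c_n$ are non-negative, summable, and independent of $(w_a)$.
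\end{lemma}

\begin{proof}
Expand each factor $e^{K_e\sigma_x\cdot\sigma_y}$ as a power series. Every resulting term is a non-negative multiple of a monomial in the scalar products of the spins. For unit vectors $u_j$, the integral $\int\prod_{j=1}^m(u_j\cdot w)\,dw$ vanishes if $m$ is odd. If $m$ is even, it equals
\[
\frac1{N(N+2)\cdots(N+m-2)}\ \sum_{\text{pairings }\Pi}\ \prod_{\{i,j\}\in\Pi}u_i\cdot u_j .
\]
Integrating out one spin therefore preserves the class of polynomials in the scalar products with non-negative coefficients. Apply this to each spin of $V\setminus\{o\}$ in turn. The sum of all the coefficients obtained is the value of the integral when all the $w_a$ coincide, which is finite.
\end{proof}

It follows that the cost of a pinning grows at most quadratically with its amplitude.

\begin{lemma}\label{lem:amplify}
Let $L\ge1$ and let $g:[0,\pi/2]\to[0,1]$ be $L$-Lipschitz. Every pinning $\xi$ satisfies
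\[
F(g\circ\xi)\le2L^2F(\xi).
\]
\end{lemma}

\begin{proof}
Set $m:=2L^2$. We have $\cos t\ge e^{-t^2}$ for $|t|\le1$, and $0\le\cos t\le e^{-t^2/2}$ for $|t|\le\pi/2$. Hence, for $s,t\in[0,\pi/2]$,
\[
\cos(g(s)-g(t))\ge e^{-L^2(s-t)^2}\ge(\cos(s-t))^m .
\]
Fix $K$, and let $\xi_0$ be the pinning with the same pins as $\xi$ and all values $0$. By Lemma~\ref{lem:expansion}, the ratio $Z_K(\xi)/Z_K(\xi_0)$ is the expectation of $\prod_{\{a,b\}}(\cos(\xi(a)-\xi(b)))^{n_{ab}}$ for a random family $n$ whose law does not depend on the values of $\xi$. Jensen's inequality gives
\[
\frac{Z_K(g\circ\xi)}{Z_K(\xi_0)}\ge\Big(\frac{Z_K(\xi)}{Z_K(\xi_0)}\Big)^m .
\]
In other words, $F_K(g\circ\xi)\le mF_K(\xi)-(m-1)F_K(\xi_0)\le mF_K(\xi)$. A second application of Jensen's inequality yields
\[
e^{-F(g\circ\xi)}\ge\mathbb E\big[e^{-mF_K(\xi)}\big]\ge e^{-mF(\xi)}.\qedhere
\]
\end{proof}

\subsection*{Comparing directions}
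Pins point only along a quarter circle. The next lemma lets them control all other directions too. Its proof uses the embedded Ising spins of \cite{Wol}.

\begin{lemma}\label{lem:monotone}
Fix a pinning and $x\in V\setminus\{o\}$. If $w,\tilde w\in\Sph$ satisfy $w^1\le\tilde w^1$ and $w^2\le\tilde w^2$, then $\rho_x(w)\le\rho_x(\tilde w)$.
\end{lemma}

\begin{proof}
Assume $w\neq\tilde w$ and set $u:=(\tilde w-w)/|\tilde w-w|$. Since $|w|=|\tilde w|$, we can write $\tilde w=\bar w+tu$ and $w=\bar w-tu$ with $t>0$ and $\bar w\perp u$. Then
\[
\rho_x(\tilde w)-\rho_x(w)=2\,\mathbf E_\xi\big[e^{\lambda(\bar w\cdot\sigma_x-1)}\sinh(\lambda t\,u\cdot\sigma_x)\big].
\]
Because $u^1,u^2\ge0$, we have $u\cdot v(\xi(a))\ge0$ for all $a\in T$. Condition on $K$ and on the projections of all spins onto $u^\perp$, which also determine the numbers $|u\cdot\sigma_y|$. The signs of the $u\cdot\sigma_y$ then form a ferromagnetic Ising model with non-negative external fields. By Griffiths' first inequality, the sign at $x$ has non-negative conditional mean. The displayed expectation is therefore non-negative.
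\end{proof}

\subsection*{The cost of steep edges}
Let $k\ge1$ and let $f$ be a real function on the vertices of $G_\xi$. Define the set of \emph{steep} edges by
\[
\Sigma_k(f):=\{e\in E(G_\xi):|\nabla_ef|>1/k\}.
\]
For a set of edges $\Sigma$, write $J(\Sigma):=\sum_{e\in\Sigma}J_e$. If the spins follow the profile $f$ closely, then every steep edge has to be paid for.

\begin{lemma}\label{lem:steep}
Let $f$ take values in $[0,\pi/2]$. Suppose that $\mathbf E_\xi|\sigma_x-v(f(x))|\le1/(192k^2)$ for every vertex $x$ of $G_\xi$. Then
\[
J(\Sigma_k(f))\le24k^2F(\xi).
\]
\end{lemma}

\begin{proof}
We first fix $K$ and recall the diamagnetic inequality. Orient each edge $e=xy$ and choose an angle $\alpha_e$. Let $Q_e$ be the rotation by $\alpha_e$ in the first two coordinates. Let $Z_K^\alpha(\xi)$ be the integral defining $Z_K(\xi)$, with $\sigma_x\cdot\sigma_y$ replaced by $\sigma_x\cdot Q_e\sigma_y$.

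Write $\sigma^1_x+i\sigma^2_x=r_xe^{i\theta_x}$ and fix all the remaining coordinates. Up to a positive factor that does not depend on $\theta$, $\alpha$ or the values of $\xi$, the integrand is
\[
\prod_{e=xy}\exp\big(K_er_xr_y\cos(\theta_x-\theta_y-\alpha_e)\big).
\]
For $c\geq0$, the function $t\mapsto e^{c\cos t}$ has non-negative Fourier coefficients. The integral over $(\theta_x)_{x\in V\setminus\{o\}}$ is thus a sum of non-negative terms multiplied by phases, and all the phases equal $1$ when $\alpha$ and $\xi$ vanish. Hence $Z^\alpha_K(\xi)\le Z_K(\xi_0)\le Z_K$, with $\xi_0$ as in the proof of Lemma~\ref{lem:amplify}. By Jensen's inequality,
\begin{equation}\label{eq:dia}
F_K(\xi)\ge\log\frac{Z^\alpha_K(\xi)}{Z_K(\xi)}\ge\sum_{e=xy}K_e\,\big\langle\sigma_x\cdot Q_e\sigma_y-\sigma_x\cdot\sigma_y\big\rangle_{K,\xi}.
\end{equation}

Call a vertex $x$ \emph{reliable} if $\langle|\sigma_x-v(f(x))|\rangle_{K,\xi}\le1/(24k^2)$. Let $\Sigma:=\Sigma_k(f)$. Let $\Sigma'$ consist of the edges of $\Sigma$ that have two reliable endpoints and satisfy $K_e\ge J_e$. Take $\alpha_e:=f(x)-f(y)$ for $e=xy\in\Sigma'$, and $\alpha_e:=0$ otherwise. For $e\in\Sigma'$ we have $Q_ev(f(y))=v(f(x))$, so the corresponding expectation in \eqref{eq:dia} is at least
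\[
1-\cos(1/k)-\frac4{24k^2}\ge\frac1{6k^2}.
\]
Therefore $J(\Sigma')\le6k^2F_K(\xi)$.

We now average over $K$. Let $Y:=\sum_{e\in\Sigma}J_e\mathbf 1_{K_e<J_e}$. By Markov's inequality, each vertex is unreliable with $\mathbf P_\xi$-probability at most $1/8$. Hence
\begin{equation}\label{eq:average}
\tfrac34J(\Sigma)\le\mathbf E_\xi\big[Y+J(\Sigma')\big]\le\mathbf E_\xi\big[Y+6k^2F_K(\xi)\big].
\end{equation}
By independence and \eqref{eq:random},
\[
\mathbf E_\xi\big[e^{Y+F_K(\xi)-F(\xi)}\big]=\mathbb E[e^Y]\le\prod_{e\in\Sigma}\Big(1+\frac{1-e^{-J_e}}2\Big)\le e^{J(\Sigma)/2}.
\]
Jensen's inequality gives $\mathbf E_\xi[Y+F_K(\xi)]\le F(\xi)+J(\Sigma)/2$. The same computation without $Y$ gives $\mathbf E_\xi[F_K(\xi)]\le F(\xi)$. Inserting both bounds into \eqref{eq:average}, we obtain $J(\Sigma)/4\le6k^2F(\xi)$.
\end{proof}

\section{Two lemmas on the $q$-energy}\label{sec:energy}

This section is deterministic. Fix a set of pins, and let $\En_q$ denote the $q$-energy on the enlarged graph, pin edges included. For $\zeta:T\to\mathbb R$, define
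\[
D(\zeta):=\min\{\En_q(f):f=\zeta\text{ on }T\}.
\]
Truncation does not increase the energy, so there is a minimizer with values in $[\min\zeta,\max\zeta]$. Fix one and call it $\widehat\zeta$. Note that $D(a\zeta+b)=|a|^qD(\zeta)$ for real $a,b$.

The first lemma is the only place where the definition of $\lambda$ enters. It says that a new pin which disagrees with the minimizer raises the energy substantially.

\begin{lemma}\label{lem:gain}
For all $x\in V\setminus\{o\}$ and $s\in\mathbb R$,
\[
D(\zeta\oplus(x,s))\ge D(\zeta)+4^{-q}\lambda\,|s-\widehat\zeta(x)|^q .
\]
\end{lemma}

\begin{proof}
Let $f$ agree with $\zeta$ on $T$, and compute energies before the new pin is added. Clarkson's inequality $|\frac{a+b}2|^q+|\frac{a-b}2|^q\le\frac12(|a|^q+|b|^q)$ gives
\[
D(\zeta)\le\En_q\Big(\frac{f+\widehat\zeta}2\Big)\le\frac{\En_q(f)+D(\zeta)}2-2^{-q}\En_q(f-\widehat\zeta).
\]
The function $f-\widehat\zeta$ vanishes at $o$, so $\En_q(f-\widehat\zeta)\ge\lambda|f(x)-\widehat\zeta(x)|^q$. Adding the energy of the new edge, we get
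\begin{align*}
\En_q(f)+\lambda|s-f(x)|^q&\ge D(\zeta)+2^{1-q}\lambda\big(|f(x)-\widehat\zeta(x)|^q+|s-f(x)|^q\big)\\
&\ge D(\zeta)+4^{1-q}\lambda\,|s-\widehat\zeta(x)|^q.\qedhere
\end{align*}
\end{proof}

The second lemma turns an extension of $e^{ik\xi}$ into an extension of $\xi$, by taking a $k$th root.

\begin{lemma}\label{lem:root}
Let $\xi$ be a pinning and $k\ge1$. Let $f,a,b$ be the minimizers with boundary values $\xi$, $\cos k\xi$, $\sin k\xi$ respectively. Suppose that $\psi:=a+ib$ satisfies $|\psi(x)-e^{ikf(x)}|\le1/2$ for every vertex $x$. Then
\[
D(\xi)\le\Big(\frac{2\pi}k\Big)^q\big(D(\cos k\xi)+D(\sin k\xi)\big)+3^qJ(\Sigma_k(f)).
\]
\end{lemma}

\begin{proof}
By assumption, $|\psi|\ge1/2$ and the principal argument of $\psi e^{-ikf}$ lies in $[-\pi/6,\pi/6]$. Set
\[
h:=f+\tfrac1k\arg(\psi e^{-ikf}).
\]
Then $e^{ikh}=\psi/|\psi|$. On $T$ we have $\psi=e^{ikf}$ and hence $h=\xi$. So $D(\xi)\le\En_q(h)$.

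On every edge, $|\nabla_eh|\le\pi/2+\pi/3\le3$. On an edge $e=xy$ outside $\Sigma_k(f)$ we have $k|\nabla_eh|\le1+\pi/3<\pi$, and therefore
\[
k|\nabla_eh|\le\frac\pi2\left|\frac{\psi(x)}{|\psi(x)|}-\frac{\psi(y)}{|\psi(y)|}\right|\le\frac\pi2\cdot\frac{|\psi(x)-\psi(y)|}{\sqrt{|\psi(x)||\psi(y)|}}\le2\pi\max\{|\nabla_ea|,|\nabla_eb|\}.
\]
Raise these bounds to the power $q$, multiply by $J_e$ and sum over the edges.
\end{proof}

\section{Stiffness via an extremal pinning}\label{sec:extremal}

We now combine the last two sections to show that every twist costs a fixed fraction of its $q$-energy.

\begin{proposition}\label{prop:stiff}
There are $\gamma>0$ and $A<\infty$, depending only on $q$, such that if $\lambda\ge AN$ then every pinning $\xi$ satisfies
\[
F(\xi)\ge\gamma D(\xi)-2 .
\]
\end{proposition}

\begin{proof}
Since $q>2$, we can fix $k\ge2$, and then $\gamma$, such that
\begin{equation}\label{eq:constants}
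\big((2\pi)^q+1\big)\,2^{q+1}k^{2-q}\le\frac13,\qquad 3^q\cdot24k^2\,\gamma=\frac13 .
\end{equation}
For a pinning $\xi$, set
\[
S(\xi):=D(\cos k\xi)+D(\sin k\xi),\qquad R(\xi):=D(\xi)+k^{-q}S(\xi).
\]
Let
\[
M:=\sup_\xi\big(\gamma R(\xi)-F(\xi)\big),
\]
where the supremum is over all pinnings, with any number of pins. It suffices to prove that $M<2$ when $\lambda/N$ is large.

\medskip\noindent\emph{Step 1: $M$ is finite.}
Let $\xi$ be a pinning, and write $x_a$ for the vertex to which the pin $a$ is attached. Extend $\xi$ to a function $h$ with values in $[0,\pi/2]$ as follows. If $x\in V\setminus\{o\}$ carries a pin, let $v(h(x))$ be the direction of $\sum_{a:x_a=x}v(\xi(a))$. Otherwise let $h(x):=0$. Put
\[
W:=\lambda\sum_{a\in T\setminus\{o\}}|h(x_a)-\xi(a)|^2.
\]
The product of the pin factors in $Z_K(\xi)$ is largest when $\sigma_x=v(h(x))$ for all $x$, and it is then at most $e^{-W/3}$. Hence $F(\xi)\ge W/3$. On the other hand, using $h$, $\cos kh$ and $\sin kh$ as competitors gives
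\[
R(\xi)\le3\En_q(h)\le3\cdot2^q\,(J(E)+W).
\]
As $\gamma\le2^{-q}/9$, we conclude that $M\le J(E)<\infty$.

\medskip
Suppose from now on that $M\ge2$. Fix a pinning $\xi$ with
\begin{equation}\label{eq:nearmax}
\gamma R(\xi)-F(\xi)\ge M-1 .
\end{equation}
Since $F(\xi)\ge0$ and $M-1\ge M/2$, we have
\begin{equation}\label{eq:basic}
R(\xi)>0,\qquad F(\xi)\le\gamma R(\xi),\qquad M\le2\gamma R(\xi).
\end{equation}
Let $f,a,b$ and $\psi=a+ib$ be as in Lemma~\ref{lem:root}.

\medskip\noindent\emph{Step 2: the spins follow the profile $f$.}
Set $\eta:=1/(192k^2)$ and $\delta:=(\eta/8)^2$. We claim that if $\lambda/N$ exceeds a constant depending only on $q$, then every vertex $x$ of $G_\xi$ satisfies
\begin{equation}\label{eq:follow}
\mathbf E_\xi|\sigma_x-v(f(x))|\le\eta\qquad\text{and}\qquad|\psi(x)-e^{ikf(x)}|\le\tfrac12 .
\end{equation}
Both quantities vanish on $T$, so let $x\in V\setminus\{o\}$. For $s\in[0,\pi/2]$, define
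\[
\Delta(s):=\max\big\{|s-f(x)|,\ |\cos ks-a(x)|,\ |\sin ks-b(x)|\big\}.
\]
Lemma~\ref{lem:gain}, applied to each of the three terms of $R$, gives
\[
R(\xi\oplus(x,s))\ge R(\xi)+\lambda\Big(\frac{\Delta(s)}{4k}\Big)^q.
\]
By \eqref{eq:nearmax}, adding this pin raises $\gamma R-F$ by at most $1$. So, by \eqref{eq:onepin},
\begin{equation}\label{eq:tail}
\rho_x(v(s))\le\exp\Big(1-\gamma\lambda\Big(\frac{\Delta(s)}{4k}\Big)^q\Big).
\end{equation}

We extend this bound to the whole sphere. For $w\in\Sph$, let
\[
w_+:=(\max\{w^1,0\},\max\{w^2,0\},0,\dots,0).
\]
Define $s_1,s_2\in[0,\pi/2]$ by $\cos s_1=w_+^1$ and $\sin s_2=w^2_+$. Since $|w_+|\le1$, both $v(s_1)$ and $v(s_2)$ dominate $w$ in the first two coordinates. Call $w$ \emph{good} if $\Delta(s_1)\le\delta$ and $\Delta(s_2)\le\delta$.

If $w$ is not good, then Lemma~\ref{lem:monotone} and \eqref{eq:tail} give $\rho_x(w)\le e^{1-c\lambda}$, where $c:=\gamma(\delta/(4k))^q$ depends only on $q$. The noisy spin $\tau_x$ has density $\rho_x/z$, so it fails to be good with probability at most $z^{-1}e^{1-c\lambda}$. By Lemma~\ref{lem:noise}, once $\lambda/N$ is large enough,
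\begin{equation}\label{eq:good}
\mathbf P_\xi(\tau_x\text{ is not good})\le\frac\eta8,\qquad\mathbf E_\xi|\tau_x-\sigma_x|\le\frac\eta4 .
\end{equation}

If $w$ is good, then $|w_+-v(f(x))|\le2\delta$. Consequently $|w-w_+|^2=1-|w_+|^2\le4\delta$, and
\[
|w-v(f(x))|\le2\delta+2\sqrt\delta\le4\sqrt\delta=\eta/2 .
\]
Together with \eqref{eq:good}, this gives $\mathbf E_\xi|\sigma_x-v(f(x))|\le\eta/4+\eta/2+2\cdot\eta/8=\eta$.

By \eqref{eq:good}, a good vector exists, so some $s$ has $\Delta(s)\le\delta$. For this $s$,
\[
|\psi(x)-e^{ikf(x)}|\le|\psi(x)-e^{iks}|+k|s-f(x)|\le(2+k)\delta\le\tfrac12 .
\]
This proves \eqref{eq:follow}.

\medskip\noindent\emph{Step 3: the amplified twists have little energy.}
Let $g(s):=(1+\cos ks)/2$. This function takes values in $[0,1]$ and is $(k/2)$-Lipschitz. By the definition of $M$ and Lemma~\ref{lem:amplify},
\[
\gamma\,2^{-q}D(\cos k\xi)=\gamma D(g\circ\xi)\le\gamma R(g\circ\xi)\le F(g\circ\xi)+M\le\frac{k^2}2F(\xi)+M .
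\]
The same holds with the sine in place of the cosine. Adding the two bounds and using \eqref{eq:basic}, we find
\begin{equation}\label{eq:S}
S(\xi)\le2^q(k^2+4)R(\xi)\le2^{q+1}k^2R(\xi).
\end{equation}

\medskip\noindent\emph{Step 4: the contradiction.}
By \eqref{eq:follow}, Lemmas~\ref{lem:steep} and~\ref{lem:root} both apply. They give
\[
D(\xi)\le(2\pi)^qk^{-q}S(\xi)+3^q\cdot24k^2F(\xi).
\]
Add $k^{-q}S(\xi)$ to both sides, and use \eqref{eq:S}, \eqref{eq:basic} and \eqref{eq:constants}:
\[
R(\xi)\le\big((2\pi)^q+1\big)2^{q+1}k^{2-q}R(\xi)+3^q\cdot24k^2\gamma\,R(\xi)\le\tfrac23R(\xi).
\]
This is impossible because $0<R(\xi)<\infty$. Hence $M<2$.
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

Let $\gamma$ be as in Proposition~\ref{prop:stiff}, and set $c:=4^{-q}\gamma$. Choose $A=A(q)$ so that $\lambda\ge AN$ implies both the conclusion of that proposition and, by Lemma~\ref{lem:noise}, the bound $z\ge e^{-c\lambda/8}$. If $\lambda<AN$, the theorem is trivial provided that $C_q\ge2A$. So assume $\lambda\ge AN$, and fix $x\ne o$.

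Let $\xi$ be the pinning with no pins and $\xi(o)=0$. Then $F(\xi)=0$ and
\[
\mathbf E_\xi[\sigma^1_x]=\mathbb E\langle\sigma_o\cdot\sigma_x\rangle_K=:m .
\]
By Lemma~\ref{lem:gain}, $D(\xi\oplus(x,1))\ge4^{-q}\lambda$. Proposition~\ref{prop:stiff} and \eqref{eq:onepin} therefore give
\begin{equation}\label{eq:one}
\rho_x(v(1))\le e^{2-c\lambda}.
\end{equation}
Apply Lemma~\ref{lem:expansion} with a single pin at $x$, divide by $Z_K$ and average over $K$. This shows that
\[
\rho_x(w)=\sum_{n\ge0}c_n\,(w^1)^n
\]
with summable coefficients $c_n\ge0$.

Let $t:=\tau^1_x$ be the first coordinate of the noisy spin. We first show that $t^2$ is close to $1$. Since $\cos1\ge1/2$, the bound \eqref{eq:one} implies
\[
\sum_{n\le c\lambda}c_n\le2^{c\lambda}e^{2-c\lambda}\le e^{2-c\lambda/4}.
\]
The moments $\mu_n:=\int(w^1)^n\,dw$ lie in $[0,1]$ and satisfy $\mu_n-\mu_{n+2}=\frac{N-1}{n+N}\mu_n$. Moreover $\sum_nc_n\mu_n=z$. Splitting the sum at $n=c\lambda$, we obtain
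\[
\mathbf E_\xi[1-t^2]=\frac1z\sum_{n\ge0}c_n\mu_n\frac{N-1}{n+N}\le\frac N{c\lambda}+e^{2-c\lambda/8}.
\]

We next show that $t$ is rarely negative. If $w^1<0$, then $\rho_x(w)\le\rho_x(v(1))$. Indeed, $\rho_x(w)$ depends only on $w^1$, so we may assume $w^2\le0$ and apply Lemma~\ref{lem:monotone}. Hence $\mathbf P_\xi(t<0)\le z^{-1}e^{2-c\lambda}\le e^{2-c\lambda/8}$.

Since $1-t\le1-t^2+2\cdot\mathbf 1_{t<0}$, the last two bounds give
\[
\mathbf E_\xi[1-t]\le\frac N{c\lambda}+3e^{2-c\lambda/8}\le\frac{C_qN}\lambda .
\]
Finally, the conditional mean of $\tau_x$ given $(K,\sigma)$ is $r\sigma_x$ for a constant $r\in[0,1]$, so $\mathbf E_\xi[t]=rm$. Also $m\ge0$, by Griffiths' inequality as in Lemma~\ref{lem:monotone}. Therefore $m\ge\mathbf E_\xi[t]\ge1-C_qN/\lambda$. \qed

\section{Proof of Theorem \ref{thm:infinite}}\label{sec:infinite}

In this section, $G$ is infinite, connected and locally finite. Energies on $G$ are computed with unit couplings.

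\subsection*{The lower bound}
Assume \eqref{eq:heat} with $d>2$, and put $r:=2d/(d-2)$. By a theorem of Varopoulos \cite{Var}, there is $C_0<\infty$ such that every finitely supported function $h$ satisfies
\begin{equation}\label{eq:sobolev}
\Big(\sum_y\deg(y)|h(y)|^r\Big)^{2/r}\le C_0\,\En_2(h).
\end{equation}
We deduce a uniform bound on $q$-capacities by the standard device of applying \eqref{eq:sobolev} to a power.

Fix $q\in(2,d)$. Since $2q/(q-2)>r$, there is $\alpha>1$ with $\alpha r=(\alpha-1)\,2q/(q-2)$. Let $f:V\to[0,1]$ be finitely supported and equal to $1$ at some vertex. Set
\[
U:=\sum_y\deg(y)f(y)^{\alpha r}\ge1.
\]
By \eqref{eq:sobolev} with $h=f^\alpha$, the mean value theorem and H\"older's inequality,
\[
U^{1-2/d}\le C_0\alpha^2\sum_{e=xy}\max\{f(x),f(y)\}^{2\alpha-2}|\nabla_ef|^2\le C_0\alpha^2\,U^{1-2/q}\,\En_q(f)^{2/q}.
\]
As $q<d$ and $U\ge1$, it follows that $\En_q(f)\ge c_0:=(C_0\alpha^2)^{-q/2}$.

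Now let $b:=\min\{\beta,\log\frac1{2(1-p)}\}$. On $G_\Lambda$, take $J_e:=b$ and $K_e:=\beta\omega(e)$. Then $\mathbb P(K_e<J_e)=1-p\le\frac12e^{-b}$, so \eqref{eq:random} holds. By truncation, capacities may be computed using functions with values in $[0,1]$, so $\lambda_q(J)\ge c_0b$. Theorem~\ref{thm:finite} gives the required bound with $C=C_q/c_0$, uniformly in $\Lambda$.

\subsection*{The upper bound \eqref{eq:MW}}
We include this classical argument for completeness. Consider a finite rooted graph with couplings $J$, fix $\sigma_o=v(0)$, and write $m:=\langle\sigma^1_x\rangle$. Let $f$ be the minimizer defining $\capa_2(x)$. Set $X:=\sum_yf(y)\partial_y$, where $\partial_y$ generates the rotation of $\sigma_y$ in the first two coordinates. Let $H:=\sum_{e=yy'}J_e\,\sigma_y\cdot\sigma_{y'}$.

Integration by parts gives $\langle X\varphi\rangle=-\langle\varphi\,XH\rangle$ for smooth $\varphi$. Taking for $\varphi$ the second coordinate $\sigma_x^2$, and then $XH$, we get
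\[
m=-\langle\sigma_x^2\,XH\rangle,\qquad\langle(XH)^2\rangle=-\langle X^2H\rangle\le\capa_2(x).
\]
By symmetry among the last $N-1$ coordinates, $\langle(\sigma^2_x)^2\rangle\le(1-m^2)/(N-1)$. The Cauchy--Schwarz inequality now gives $(N-1)m^2\le(1-m^2)\capa_2(x)$, which is \eqref{eq:MW}.

\subsection*{Quasi-transitive graphs}
If $G$ is recurrent, then the effective conductance between a given vertex and the root of $G_\Lambda$ tends to $0$ as $\Lambda\uparrow V$. So $m_N(\beta,1)=0$ for every $\beta$, by \eqref{eq:MW}. If $G$ is quasi-transitive and transient, then it satisfies \eqref{eq:heat} with $d=3$. This is a consequence of the theorems of Gromov, Trofimov and Varopoulos; see \cite[Sections 5 and 14]{Woe}. The lower bound above then applies, and Theorem~\ref{thm:infinite} is proved. \qed

\subsection*{A universal constant for Cayley graphs}
By \cite{LMTT}, there is a universal $\eps>0$ such that, in every transient Cayley graph, balls of radius $n$ contain at least $\eps n^3$ vertices. By the inequality of Coulhon and Saloff-Coste \cite{CSC}, every finite set $S$ then has at least $c|S|^{2/3}$ vertices with a neighbour outside $S$, for a universal $c>0$. Integrating over level sets gives
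\[
c\,\Big(\sum_yh(y)^{3/2}\Big)^{2/3}\le\sum_y\max_{y'\sim y}\,\max\{h(y)-h(y'),0\}
\]
for every finitely supported $h\ge0$. Take $h=f^{10}$, with $f$ as in the proof of the lower bound, and put $U:=\sum_yf(y)^{15}\ge1$. H\"older's inequality yields
\[
c\,U^{2/3}\le10\,U^{3/5}\,\En_{5/2}(f)^{2/5}.
\]
Thus $\En_{5/2}(f)\ge(c/10)^{5/2}$, and Theorem~\ref{thm:finite} with $q=5/2$ gives a constant $C$ that does not depend on the graph.

\begin{thebibliography}{99}

\bibitem{AMMSS} E.~Abbe, L.~Massouli\'e, A.~Montanari, A.~Sly and N.~Srivastava, \emph{Group synchronization on grids}, Math. Stat. Learn. \textbf{1} (2018).

\bibitem{Bal} T.~Balaban, \emph{A low temperature expansion for classical $N$-vector models. I. A renormalization group flow}, Comm. Math. Phys. \textbf{167} (1995).

\bibitem{BB} M.~T.~Barlow and R.~F.~Bass, \emph{Random walks on graphical Sierpinski carpets}, in: Random Walks and Discrete Potential Theory, Cambridge University Press, 1999.

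\bibitem{BPP} I.~Benjamini, R.~Pemantle and Y.~Peres, \emph{Unpredictable paths and percolation}, Ann. Probab. \textbf{26} (1998).

\bibitem{BFS} D.~Brydges, J.~Fr\"ohlich and T.~Spencer, \emph{The random walk representation of classical spin systems and correlation inequalities}, Comm. Math. Phys. \textbf{83} (1982).

\bibitem{BCV} R.~Burioni, D.~Cassi and A.~Vezzani, \emph{Inverse Mermin--Wagner theorem for classical spin models on graphs}, Phys. Rev. E \textbf{60} (1999).

\bibitem{Cas} D.~Cassi, \emph{Phase transitions and random walks on graphs: a generalization of the Mermin--Wagner theorem to disordered lattices, fractals, and other discrete structures}, Phys. Rev. Lett. \textbf{68} (1992).

\bibitem{Chen} J.~P.~Chen, \emph{Statistical mechanics of Bose gas in Sierpinski carpets}, arXiv:1202.1274.

\bibitem{CSC} T.~Coulhon and L.~Saloff-Coste, \emph{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana \textbf{9} (1993).

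\bibitem{DGRSY} H.~Duminil-Copin, S.~Goswami, A.~Raoufi, F.~Severo and A.~Yadin, \emph{Existence of phase transition for percolation using the Gaussian free field}, Duke Math. J. \textbf{169} (2020).

\bibitem{EST} P.~Easo, F.~Severo and V.~Tassion, \emph{Counting minimal cutsets and $p_c<1$}, Forum Math. Pi (2025).

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. \textbf{50} (1976).

\bibitem{GS} C.~Garban and T.~Spencer, \emph{Continuous symmetry breaking along the Nishimori line}, J. Math. Phys. \textbf{63} (2022); arXiv:2109.01617.

\bibitem{Han} X.~Han, \emph{A few observations around Gaussian domination and continuous symmetry breaking for spin $O(N)$ model}, arXiv:2512.13449.

\bibitem{HST} I.~Hartarsky, F.~Severo and A.~Teixeira, \emph{Weighted isoperimetry implies percolation}, arXiv:2609.07768.

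\bibitem{KK} T.~Kennedy and C.~King, \emph{Spontaneous symmetry breakdown in the abelian Higgs model}, Comm. Math. Phys. \textbf{104} (1986).

\bibitem{LMTT} R.~Lyons, A.~Mann, R.~Tessera and M.~Tointon, \emph{Explicit universal minimal constants for polynomial growth of groups}, J. Group Theory \textbf{26} (2023).

\bibitem{MW} F.~Merkl and H.~Wagner, \emph{Recurrent random walks and the absence of continuous symmetry breaking on graphs}, J. Stat. Phys. \textbf{75} (1994).

\bibitem{OAI} OpenAI, \emph{Spontaneous magnetization in the quantum Heisenberg ferromagnet}, preprint (2026), github.com/openai/math.

\bibitem{PS} R.~Pemantle and J.~E.~Steif, \emph{Robust phase transitions for Heisenberg and other models on general trees}, Ann. Probab. \textbf{27} (1999).

\bibitem{Var} N.~Th.~Varopoulos, \emph{Isoperimetric inequalities and Markov chains}, J. Funct. Anal. \textbf{63} (1985).

\bibitem{Woe} W.~Woess, \emph{Random Walks on Infinite Graphs and Groups}, Cambridge University Press, 2000.

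\bibitem{Wol} U.~Wolff, \emph{Collective Monte Carlo updating for spin systems}, Phys. Rev. Lett. \textbf{62} (1989).

\end{thebibliography}

\end{document}
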